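\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{corollarya}[theorema]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\nv}{\boldsymbol{n}}
\newcommand{\cv}{\boldsymbol{c}}
\newcommand{\xv}{\boldsymbol{x}}
\newcommand{\yv}{\boldsymbol{y}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\,\mathrm{d}}
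\newcommand{\der}{\mathfrak{d}}

\title{Spectral determination of convex billiards with curvature jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Analytic polygons are closed $C^1$ convex curves made of finitely many real-analytic arcs of positive curvature, with a jump of the curvature wherever two arcs meet. We prove that a generic analytic polygon with at least three arcs is determined up to isometry, among all analytic polygons, by its marked length spectrum. This answers the question of Guillemin and Melrose for generic tables in this class. No symmetry or proximity to a circle is assumed, the generic conditions are explicit, and only the maximal lengths of the $(1,q)$-periodic trajectories as $q\to\infty$ are needed. We also show that these tables have no nontrivial deformations with constant unmarked length spectrum.
\end{abstract}

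\noindent\textbf{Keywords:} Billiards, marked length spectrum, inverse problems, curvature jumps, sliding trajectories

\section{Introduction}

A \emph{billiard trajectory} inside a closed convex plane curve $\Gamma$ is a polygonal line with vertices on $\Gamma$ whose two sides at each vertex make equal angles with the curve. Birkhoff~\cite{Birkhoff} showed that a strictly convex curve has $(m,q)$-periodic trajectories, which close after $m$ turns and $q$ impacts, for every rotation number $m/q\in(0,1/2]$. The lengths of all periodic trajectories form the \emph{length spectrum}. The \emph{marked length spectrum} assigns to each $m/q$ the largest length of an $(m,q)$-periodic trajectory. It is equivalent to Mather's $\beta$-function~\cite{Siburg}. We write $L_q$ for its value at $1/q$, which is also the largest perimeter of a convex $q$-gon inscribed in $\Gamma$.

Guillemin and Melrose~\cite{GM} asked whether two strictly convex tables with the same marked length spectrum must be isometric. This is the dynamical counterpart of asking whether one can hear the shape of a drum.

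Clarke and Ram\'irez-Ros~\cite{CRR} studied \emph{circular polygons}, the $C^1$ strictly convex curves made of circular arcs. They found that the curvature jumps allow a trajectory sliding along the boundary to choose, within a cone, its number of impacts on each arc, together with one sign per arc. The length of such a trajectory is then a function of several independent integers, and they computed its leading term. We turn this freedom into a tool for the inverse problem.

We say that $\Gamma$ is an \emph{analytic $k$-gon} if it is a closed convex $C^1$ curve made of $k\ge1$ closed real-analytic arcs $\Gamma_j$ of positive curvature $\kappa$, and $\kappa$ jumps at each of the $k$ \emph{nodes} where the arcs meet. The \emph{Lazutkin length} of $\Gamma_j$ is $\Lambda_j=\int_{\Gamma_j}\kappa^{2/3}\rmd s$. We use two hypotheses.
\begin{itemize}
\item[({\bf R})] The numbers $\Lambda_1,\dots,\Lambda_k$ are linearly independent over $\Q$.
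\item[({\bf T})] At some node, the one-sided derivatives of all orders of the curvature generate a field of infinite transcendence degree over $\Q$.
\end{itemize}
Both hold on a dense $G_\delta$ set of tables, see Lemma~\ref{lem:generic}. We call two tables \emph{isospectral} when $\tilde L_q-L_q=O(q^{-N})$ for every $N$. This is much weaker than equality of their marked length spectra. Our main result is the following.

\begin{theorema}\label{thm:A}
Let $\Gamma$ be an analytic $k$-gon with $k\ge3$ that satisfies {\rm({\bf R})} and {\rm({\bf T})}. Every analytic polygon isospectral to $\Gamma$ is isometric to $\Gamma$.
\end{theorema}

The second polygon need not be generic or close to $\Gamma$, and it may have any number of arcs. For deformations the marking can be dropped.

\begin{corollarya}\label{cor:B}
Let $(\Gamma^t)_{t\in[0,1]}$ be a family of analytic polygons, continuous in the Hausdorff metric, all with the same length spectrum. If $\Gamma^0$ is as in Theorem~\ref{thm:A}, then every $\Gamma^t$ is isometric to $\Gamma^0$.
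\end{corollarya}

Without ({\bf T}), at most two real numbers remain undetermined.

\begin{theorema}\label{thm:C}
Let $\Gamma$ be an analytic $k$-gon with $k\ge3$ that satisfies {\rm({\bf R})}, and let $\tilde\Gamma$ be an isospectral analytic polygon. Then $\tilde\Gamma$ has $k$ arcs. Up to a reflection and a cyclic relabelling, it has the same Lazutkin lengths as $\Gamma$ and the same ratios of curvatures at the nodes. The two curves are isometric in each of the following cases:
\begin{enumerate}[(a)]
\item their curvatures agree to first order on one side of one node;
\item both are circular polygons.
\end{enumerate}
\end{theorema}

These three results are proved in Section~\ref{sec:determination}. They rest on a complete asymptotic description of $L_q$, given in Lemma~\ref{lem:fundamental}, whose first terms are as follows. Set $\Lambda=\sum_j\Lambda_j$ and $\lambda_j=\Lambda_j/\Lambda$. Let $\nu_j^3$ be the ratio of the radii of curvature after and before the $j$-th node.

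\begin{theorema}\label{thm:D}
For every analytic $k$-gon there are $c_4\in\R$ and $\xi^0\in\R^k$, with $\sum_j\xi^0_j=0$, such that
\[
L_q=|\Gamma|-\frac{\Lambda^3}{24q^2}+\frac{c_3}{q^3}+\frac{c_4-\Lambda^3\Delta(q)/8}{q^4}+O(q^{-5}),
\]
where
\[
c_3=\frac{\Lambda^3}{24}\sum_{j=1}^k\frac{|\nu_j-1|}{\sqrt{\nu_j^2+\nu_j+1}},\qquad
\Delta(q)=\min_{\substack{\nv\in\Z^k\\ n_1+\dots+n_k=q}}\ \sum_{j=1}^k\frac{(n_j-q\lambda_j-\xi^0_j)^2}{\lambda_j}.
\]
\end{theorema}

Smooth ovals behave very differently. For them, Marvizi and Melrose~\cite{MM} expanded $L_q$ in even powers of $1/q$ with constant coefficients. These coefficients are integrals over the whole curve, and Buhovsky and Kaloshin~\cite{BK} built non-isometric $C^\infty$ ovals for which all of them agree. So the $C^\infty$ analogue of Theorem~\ref{thm:A}, for all ovals and with our notion of isospectrality, is false. The positive results known to us fall into three groups.
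\begin{enumerate}[(i)]
\item \emph{Integrable tables.} Discs and ellipses are recognised through their caustics. See~\cite{Siburg,KS}, and~\cite{Huang,OpenAI} for recent progress on the underlying Birkhoff conjecture.
\item \emph{Symmetric tables.} Colin de Verdi\`ere~\cite{CdV} proved rigidity under deformations for generic analytic tables with two axes of symmetry. De Simoi, Kaloshin and Wei~\cite{DKW} did so for smooth tables with one axis that are close to a circle. Zelditch~\cite{Zelditch} determined generic analytic domains with one axis from their Laplace spectrum. For generic ovals without symmetry, the marked length spectrum gives the eigenvalues of the maximal periodic orbits~\cite{HKS}.
\item \emph{Hyperbolic tables.} De Simoi, Kaloshin and Leguil~\cite{DKL} determined generic analytic open dispersing billiards with symmetries from lengths marked by itineraries. Finamore and Leguil~\cite{FL} determined Sinai billiards from an enriched marked spectrum. The work closest to ours is that of Chen, Kaloshin and Zhang~\cite{CKZ}, who proved rigidity under deformations for piecewise analytic Bunimovich stadia.
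\end{enumerate}
We know of no earlier infinite-dimensional class of strictly convex tables without symmetry whose members are determined by their marked length spectra. Our results do not answer the question for $C^\infty$ or globally analytic ovals. They also leave open the cases $k\le2$ and the tables that violate ({\bf R}). We do not know whether ({\bf T}), which fails for polygons with algebraic arcs, can be removed from Theorem~\ref{thm:A}.

The proof has three ingredients. First, the sliding dynamics along each arc is integrable to all orders. So the length of a trajectory with $n_j$ impacts on $\Gamma_j$ is a function $\cL(n_1,\dots,n_k)$, built from one term per arc and one \emph{scattering function} per node. Second, the maximal trajectory must round the numbers $q\lambda_j$ to integers. Under ({\bf R}) the rounding errors are dense in an open set, so the single sequence $L_q$ reveals the full expansion of $\cL$ in $k$ variables. Third, the scattering function of a node determines the Taylor series of both adjacent arcs, up to two parameters that ({\bf T}) eliminates. Analytic continuation then gives the whole curve, as in~\cite{CdV,Zelditch,DKL}.

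Section~\ref{sec:polygons} fixes notation, and Section~\ref{sec:arc} recalls the normal form along an arc. The fundamental lemma and Theorem~\ref{thm:D} are proved in Section~\ref{sec:fundamental}. We recover the scattering functions in Section~\ref{sec:symbols}, the nodes in Section~\ref{sec:node} and the table in Section~\ref{sec:determination}. Two routine proofs are given in the appendices.

\section{Analytic polygons}\label{sec:polygons}

Here we introduce our curves and coordinates on the space of lines. We identify $\R^2$ with $\mathbb C$, and parametrise a convex curve by the angle $\psi$ of its outer normal.

\begin{definition}
An \emph{analytic $k$-gon} is a closed convex $C^1$ curve for which there are angles $a_0<\dots<a_k=a_0+2\pi$ and functions $\rho_j$, real analytic and positive near $[a_{j-1},a_j]$, such that the radius of curvature is $\rho=\rho_j$ on $(a_{j-1},a_j)$ and
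\[
r_j^-:=\rho_j(a_j)\ne r_j^+:=\rho_{j+1}(a_j).
\]
Indices are read modulo $k$, with the corresponding shift of angles by $2\pi$.
\end{definition}

Thus $\Lambda_j=\int_{a_{j-1}}^{a_j}\rho_j^{1/3}\rmd\psi$ and $\nu_j=(r_j^+/r_j^-)^{1/3}\ne1$. The support function $h$ of $\Gamma$ is $C^1$. On $[a_{j-1},a_j]$ it agrees with an analytic solution $h_j$ of $h_j''+h_j=\rho_j$. The points of $\Gamma$ are $z(\psi)=(h(\psi)+\rmi h'(\psi))\rme^{\rmi\psi}$, and $|\Gamma|=\int_0^{2\pi}h$.

Let $(\varphi,p)$ denote the line $\langle z,\rme^{\rmi\varphi}\rangle=p$. The line through $z(\psi)$ with normal angle $\psi+\theta$ is
\[
\ell(\psi,\theta)=\big(\psi+\theta,\ h(\psi)\cos\theta+h'(\psi)\sin\theta\big),
\]
and the reflection at $z(\psi)$ sends $\ell(\psi,-\theta)$ to $\ell(\psi,\theta)$. If $G$ is a function or a form on the space of lines, we write
\[
[G](\psi,\theta)=G(\ell(\psi,\theta))-G(\ell(\psi,-\theta)).
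\]
Differentiation gives
\begin{equation}\label{eq:generating}
[p\rmd\varphi]=\mathrm d\big(2h(\psi)\sin\theta\big),\qquad
\ell^*(\mathrm dp\wedge\mathrm d\varphi)=\rho(\psi)\sin\theta\rmd\psi\wedge\mathrm d\theta .
\end{equation}
The generating function $2h(\psi)\sin\theta$ is the one used by Bialy and Mironov~\cite{BM}.

\begin{lemma}\label{lem:perimeter}
Given $\varphi_0\le\dots\le\varphi_q=\varphi_0+2\pi$, set $\psi_i=(\varphi_i+\varphi_{i-1})/2$ and $\theta_i=(\varphi_i-\varphi_{i-1})/2$. Then
\[
\sum_{i=1}^q2h(\psi_i)\sin\theta_i\le L_q,
\]
with equality if the $\varphi_i$ are the normal angles of the sides of a maximal $(1,q)$-periodic trajectory.
\end{lemma}

\begin{proof}
Summation by parts turns the sum into $\sum_i\langle z(\psi_{i+1})-z(\psi_i),\rmi\rme^{\rmi\varphi_i}\rangle$. This is at most the perimeter of the convex polygon with vertices $z(\psi_i)$. It equals that perimeter for a trajectory.
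\end{proof}

Fix $k\ge3$, the angles $a_j$ and $\sigma>0$. Let $\mathcal B$ be the Banach space of $k$-tuples $(\rho_j)$ such that $\rho_j$ is real on the real axis, bounded and holomorphic in the complex $\sigma$-neighbourhood of $[a_{j-1},a_j]$, and the closing condition $\int_0^{2\pi}\rho\,\rme^{\rmi\psi}\rmd\psi=0$ holds. The tuples that define analytic $k$-gons form an open subset of $\mathcal B$.

\begin{lemma}\label{lem:generic}
Hypotheses {\rm({\bf R})} and {\rm({\bf T})} hold on a dense $G_\delta$ subset of this open set.
\end{lemma}

The proof is in Appendix~\ref{app:generic}.

\section{Sliding along one arc}\label{sec:arc}

The next lemma is the normal form of Lazutkin~\cite{Lazutkin} and Marvizi--Melrose~\cite{MM}, written for support functions. We prove it in this form in Appendix~\ref{app:normal}. The symbol $O(\theta^\infty)$ means $O(\theta^N)$ for every $N$, uniformly in the other variables.

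\begin{lemma}\label{lem:normal}
Let $h$ be one of the functions $h_j$ and $\rho=h+h''$. There are smooth functions
\[
H(\varphi,\epsilon)=h(\varphi)-\tfrac12\rho(\varphi)^{1/3}\epsilon+O(\epsilon^2),\qquad
y(\psi,\theta)=\rho(\psi)^{1/3}\theta+O(\theta^3),
\]
with $y$ odd in $\theta$, that have the following properties. Define coordinates $(\tau,\epsilon)$ on the lines close to the tangent lines by
\[
p=H(\varphi,\epsilon),\qquad \tau=\tau(\varphi,\epsilon)=-\int_a^\varphi\partial_\epsilon H(\phi,\epsilon)\rmd\phi,
\]
where $a$ is any base point. Then $\mathrm dp\wedge\mathrm d\varphi=\mathrm d\tau\wedge\mathrm d\epsilon$ and, up to $O(\theta^\infty)$,
\begin{enumerate}[(a)]
\item $\epsilon(\ell(\psi,\pm\theta))=y^2$;
\item $[\tau]=y$;
\item $2h(\psi)\sin\theta=\frac23y^3+\int_{\psi-\theta}^{\psi+\theta}H(\varphi,y^2)\rmd\varphi$.
\end{enumerate}
The Taylor series of $H-h$ in $\epsilon$ depends only on $\rho$.
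\end{lemma}

Geometrically, $H(\cdot,y^2)$ is the support function of an approximate caustic with Lazutkin parameter $\frac23y^3$. We write $H_j$ and $\tau_j$ for the functions of the $j$-th arc. They are defined slightly beyond its endpoints.

\section{The fundamental lemma for analytic polygons}\label{sec:fundamental}

We now compute $L_q$ to all orders. A sliding trajectory follows one approximate caustic along each arc, and passes to the next one along a common tangent. Let $\omega_j\approx a_j$ be the normal angle of that tangent, with $\omega_0=\omega_k-2\pi$. Set
\[
\cF(\yv,\omega;\nv)=\sum_{j=1}^k\Big(\tfrac23n_jy_j^3+\int_{\omega_{j-1}}^{\omega_j}H_j(\varphi,y_j^2)\rmd\varphi\Big).
\]
The critical points of $\cF$ in $(\yv,\omega)$ with $y_j>0$ are the solutions of
\begin{equation}\label{eq:critical}
H_j(\omega_j,y_j^2)=H_{j+1}(\omega_j,y_{j+1}^2),\qquad
n_jy_j=\tau_j(\omega_j,y_j^2)-\tau_j(\omega_{j-1},y_j^2).
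\end{equation}
Put $n_j=x_j/\delta$, $y_j=\delta Y_j$ and $\omega_j=a_j+\delta\Phi_j$, and divide the first equation by $\delta^2$. Since $h_j$ and $h_{j+1}$ agree to first order at $a_j$, we obtain a system that is smooth up to $\delta=0$, where it reads
\begin{equation}\label{eq:limit}
\Phi_j^2=\frac{(r_j^+)^{1/3}Y_{j+1}^2-(r_j^-)^{1/3}Y_j^2}{r_j^+-r_j^-},\qquad x_jY_j=\frac{\Lambda_j}2 .
\end{equation}
The first relation is the transition law of~\cite{Hubacher,Balint}, written in our coordinates. At $\xv=\lambda$ we have $Y_j=\Lambda/2$ and
\begin{equation}\label{eq:inside}
0<|\Phi_j|=\frac{\Lambda}{2}\big((r_j^+)^{2/3}+(r_j^+r_j^-)^{1/3}+(r_j^-)^{2/3}\big)^{-1/2}<\frac\Lambda2(r_j^\pm)^{-1/3}.
\end{equation}
So there are $2^k$ nondegenerate solutions. They continue smoothly to small $\delta$ and to $\xv$ in a small neighbourhood $\mathcal U\subset\R^k$ of $\lambda$. We label them by the signs $\varsigma_j$ of $(r_j^+-r_j^-)\Phi_j$. The pairs $(n_j,\varsigma_j)$ play the role of the symbols of~\cite{CRR}.

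Let $\cL^\varsigma(\nv)$ be the corresponding critical value of $\cF$. It is smooth in $(\xv,\delta)$ and depends only on $\xv/\delta$. Hence
\[
\cL^\varsigma(\nv)\sim|\Gamma|+\sum_{d\ge2}\cL^\varsigma_d(\nv),
\]
where $\cL_d^\varsigma$ is homogeneous of degree $-d$. Each $\cL^\varsigma_d$ is analytic near $\lambda$, because the Taylor coefficients in $\delta$ of the scaled system are polynomials. We omit $\varsigma$ when all signs are positive.

\begin{definition}
For small $\epsilon,\epsilon'>0$ with ratio close to $1$, the \emph{scattering function} $S_j(\epsilon,\epsilon')$ is the value of
\[
\omega\mapsto\int_{a_j}^\omega\big(H_j(\varphi,\epsilon)-H_{j+1}(\varphi,\epsilon')\big)\rmd\varphi
\]
at its local maximum near $a_j$.
\end{definition}

The same scaling gives $S_j\sim\sum_{d\ge3}S_{j,d}$, with $S_{j,d}$ analytic and homogeneous of degree $d/2$. At leading order the function to be maximised is a cubic in $\omega-a_j$, whose two critical values are $\pm S_{j,3}$, with
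\begin{equation}\label{eq:S3}
S_{j,3}(\epsilon,\epsilon')=\tfrac13|\nu_j^3-1|^{-1/2}\,|\nu_j\epsilon'-\epsilon|^{3/2}.
\end{equation}
Eliminating $\omega$, we see that $\cL(\nv)$ is a critical value in $\yv$ of $\frac23\sum_jn_jy_j^3+\cW(\yv)$, where
\begin{equation}\label{eq:W}
\cW(\yv)=\sum_j\int_{a_{j-1}}^{a_j}H_j(\varphi,y_j^2)\rmd\varphi+\sum_jS_j(y_j^2,y_{j+1}^2)
=|\Gamma|-\tfrac12\sum_j\Lambda_jy_j^2+O(|\yv|^3).
\end{equation}
The first sum is even in each $y_j$. Therefore, for every $\varsigma$,
\begin{equation}\label{eq:L23}
\cL_2^\varsigma=-\sum_j\frac{\Lambda_j^3}{24n_j^2},\qquad
\cL_3^\varsigma=\sum_j\varsigma_jS_{j,3}(\epsilon_j,\epsilon_{j+1}),\qquad
\epsilon_j=\Big(\frac{\Lambda_j}{2n_j}\Big)^2 .
\end{equation}
For circular polygons, the term $\cL_2$ appears in~\cite{CRR}.

\begin{lemma}[Fundamental Lemma]\label{lem:fundamental}
If $\mathcal U$ is small enough, then
\[
L_q=\max\Big\{\cL(\nv):\nv\in\Z^k\cap q\,\mathcal U,\ \sum\nolimits_jn_j=q\Big\}+O(q^{-\infty}).
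\]
\end{lemma}

\begin{proof}
We take $\delta=1/q$ throughout.

\emph{Lower bound.} Fix $\nv$ as in the statement, and let $(\yv,\omega)$ be the critical point with positive signs. Divide $[\omega_{j-1},\omega_j]$ into $n_j$ intervals over each of which the increasing function $\tau_j(\cdot,y_j^2)$ grows by $y_j$. This is possible by~\eqref{eq:critical}. Write such an interval as $[\psi-\theta,\psi+\theta]$. Parts (a) and (b) of Lemma~\ref{lem:normal} give $y(\psi,\theta)=y_j+O(q^{-\infty})$. In particular $\theta=\delta(Y_j\rho_j(\psi)^{-1/3}+o(1))$.

By~\eqref{eq:inside}, the first and last midpoints $\psi$ lie in $(a_{j-1},a_j)$. So all of them do, and $h_j(\psi)=h(\psi)$. Adding the identities of Lemma~\ref{lem:normal}(c) and applying Lemma~\ref{lem:perimeter}, we get $L_q\ge\cL(\nv)+O(q^{-\infty})$. In particular,
\begin{equation}\label{eq:crude}
L_q\ge|\Gamma|-\Lambda^3/(24q^2)+O(q^{-3}).
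\end{equation}

\emph{Upper bound.} Take a maximal trajectory, with impacts $(\psi_i,\theta_i)$. Since $L_q\to|\Gamma|$, strict convexity gives $\max_i\theta_i\to0$. Let $n_j$ be the number of impacts with $\psi_i\in[a_{j-1},a_j)$. Let $\omega_j$ be the normal angle of the side that passes the $j$-th node.

Fix $j$, and set $\eta_i=y(\psi_i,\theta_i)$ for the impacts on the $j$-th arc. Parts (a) and (b) of Lemma~\ref{lem:normal} give
\[
\eta_{i+1}=\eta_i+O(\eta_i^\infty),\qquad \sum_i\eta_i=\Lambda_j/2+o(1).
\]
Hence $\sum_i|\log(\eta_{i+1}/\eta_i)|=O(\sum_i\eta_i^2)=o(1)$. If $y_j$ denotes the first $\eta_i$, it follows that $n_jy_j\to\Lambda_j/2$ and $\eta_i=y_j+O(y_j^\infty)$.

A short chord makes comparable angles with $\Gamma$ at its two ends, since $\rho$ is bounded above and below. Thus all $y_j$ are comparable to each other, and hence to $1/q$. The side with normal angle $\omega_j$ has one end on each side of the node, so $\omega_j-a_j=O(1/q)$. Lemmas~\ref{lem:perimeter} and~\ref{lem:normal} now show that~\eqref{eq:critical} holds up to $O(q^{-\infty})$, and that
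\[
L_q=\cF(\yv,\omega;\nv)+O(q^{-\infty})=|\Gamma|-\sum_j\frac{\Lambda_j^3}{24n_j^2}+O(q^{-3}).
\]
On the simplex $\sum_jx_j=1$, the function $\sum_j\Lambda_j^3/x_j^2$ attains its minimum $\Lambda^3$ only at $\lambda$. So~\eqref{eq:crude} forces $\nv/q\to\lambda$. Then $(Y,\Phi)$ approaches the set of $2^k$ nondegenerate solutions of~\eqref{eq:limit}, and it lies within $O(q^{-\infty})$ of an exact solution of the scaled system. Therefore $L_q=\cL^\varsigma(\nv)+O(q^{-\infty})$ for some $\varsigma$. By~\eqref{eq:L23} we have $\cL^\varsigma(\nv)\le\cL(\nv)$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $\V=\{\xi\in\R^k:\sum_j\xi_j=0\}$ and $\|\xi\|^2=\sum_j\xi_j^2/\lambda_j$. Write $\nv=q\lambda+\xi$ with $\xi\in\V$. The restriction of $\cL_2$ to $\lambda+\V$ has a nondegenerate maximum at $\lambda$. Hence there are $c,C>0$ with
\[
\cL(q\lambda+\xi)-\cL(q\lambda)\le q^{-4}\big(C\|\xi\|-c\|\xi\|^2\big).
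\]
So only bounded $\xi$ compete for the maximum. For these, Taylor's formula and~\eqref{eq:L23} give
\begin{equation}\label{eq:quadratic}
\cL(q\lambda+\xi)=|\Gamma|-\frac{\Lambda^3}{24q^2}+\frac{\cL_3(\lambda)}{q^3}
+\frac{c_4-\Lambda^3\|\xi-\xi^0\|^2/8}{q^4}+O(q^{-5}).
\end{equation}
Here $\xi^0\in\V$ and $c_4$ come from completing the square with the linear term $\nabla\cL_3(\lambda)\cdot\xi$. Finally, $\cL_3(\lambda)=c_3$ by~\eqref{eq:S3}.
\end{proof}

\section{Recovering the scattering functions}\label{sec:symbols}

The data $L_q$ do not tell us how the $q$ impacts are shared among the arcs. We recover this information here. Objects attached to the second table carry a tilde. A function is \emph{separable} if it is a sum of functions of one variable.

\begin{definition}
Two nodes, with scattering functions $S$ and $\tilde S$, are \emph{equivalent} if $S_d-\tilde S_d$ is separable for every $d\ge3$.
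\end{definition}

\begin{proposition}\label{prop:decode}
Let $\Gamma$ be an analytic $k$-gon with $k\ge3$ that satisfies {\rm({\bf R})}, and let $\tilde\Gamma$ be an isospectral analytic polygon. Then $\tilde\Gamma$ has $k$ arcs. After a reflection, if needed, and a cyclic relabelling, $\tilde\Lambda_j=\Lambda_j$ and the $j$-th nodes are equivalent for all $j$.
\end{proposition}

\begin{proof}
\emph{Step 1: arithmetic progressions.} By Theorem~\ref{thm:D}, $\tilde\Lambda=\Lambda$ and $\Delta(q)-\tilde\Delta(q)$ converges as $q\to+\infty$. The sequence $\Delta(q)$, $q\in\Z$, is a continuous function of $q\lambda$ modulo $\Z^k$, so it is almost periodic. The same holds for $\tilde\Delta$. Hence $\Delta-\tilde\Delta$ is constant on $\Z$.

Expanding the square, we find
\[
\Delta(q)+q^2=\min_{n_1+\dots+n_k=q}\ \sum_jf_j(n_j),\qquad f_j(n)=(n-\xi_j^0)^2/\lambda_j .
\]
The increments
\[
t_j(n)=f_j(n)-f_j(n-1)=(2n-1-2\xi^0_j)/\lambda_j,\qquad n\in\Z,
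\]
form an arithmetic progression $\cA_j$. For $t$ outside these progressions, set $n_j(t)=\max\{n:t_j(n)<t\}$. Then $\nv(t)$ is the unique minimiser of $\sum_j(f_j(n_j)-tn_j)$ in $\Z^k$. This is the classical divisor method of apportionment~\cite{BY}. It follows that the increments of $\Delta(q)+q^2$ list the elements of all the $\cA_j$ in increasing order, with multiplicity. Moreover, $\sum_jn_j(t)$ is the last $q$ whose increment is less than $t$. Consequently, as multisets,
\[
\bigsqcup_j\cA_j=\bigsqcup_i\tilde\cA_i,\qquad\text{and}\qquad\sum_jn_j(t)=\sum_i\tilde n_i(t).
\]

Each $\tilde\cA_i$ shares two points with some $\cA_j$, so $\tilde\lambda_i/\lambda_j\in\Q$. By ({\bf R}) this index $j=j(i)$ is unique. We call it the \emph{class} of the $i$-th arc of $\tilde\Gamma$. Incommensurable progressions share at most one point. So $\cA_j$ agrees with $\bigsqcup_{j(i)=j}\tilde\cA_i$ outside a finite set, and hence everywhere, by periodicity. Thus there are integers $m_i\ge1$ and $b_i$ with $\tilde t_i(n)=t_{j(i)}(m_in-b_i)$. This gives
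\begin{equation}\label{eq:floor}
\tilde\lambda_i=\frac{\lambda_{j(i)}}{m_i},\qquad\sum_{j(i)=j}\frac1{m_i}=1,\qquad
\tilde n_i(t)=\Big\lfloor\frac{n_{j(i)}(t)+b_i}{m_i}\Big\rfloor .
\end{equation}

\emph{Step 2: the maximal symbols.} Let $\nv=q\lambda+\xi\in\Z^k$, where $\xi$ lies in
\[
\mathcal O=\{\xi\in\V:|\xi_j-\xi^0_j|<1/4\text{ for all }j\}.
\]
Then $t_j(n_j)<2q-\frac12$ and $t_j(n_j+1)>2q+\frac12$. So $\nv=\nv(2q)$, and $2q$ is at distance at least $\frac12$ from all the progressions of both tables. Therefore $\nv$ and $\tilde\nv=\tilde\nv(2q)$ realise the minima $\Delta(q)$ and $\tilde\Delta(q)$, and every other integer vector with sum $q$ loses at least $\frac12$. By~\eqref{eq:quadratic} and Lemma~\ref{lem:fundamental},
\begin{equation}\label{eq:equal}
\cL(\nv)=\tilde\cL(\tilde\nv)+O(q^{-\infty}).
\end{equation}

\emph{Step 3: equality of expansions.} Fix a residue class of $\nv$ modulo $\prod_im_i$. On it,~\eqref{eq:floor} reads $\tilde\nv=M\nv+\cv$, where $(M\nv)_i=n_{j(i)}/m_i$ and $\cv$ depends only on the residue class. Note that $M\lambda=\tilde\lambda$. Taylor's formula gives an expansion
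\[
\cL(\nv)-\tilde\cL(M\nv+\cv)\sim\sum_dg_d(\nv),
\]
with $g_d$ analytic near $\lambda$ and homogeneous of degree $-d$. At $\nv=q\lambda+\xi$ this becomes $\sum_Nq^{-N}R_N(\xi)$, where
\[
R_N(\xi)=\sum_{d+r=N}\frac1{r!}D^rg_d(\lambda)\,\xi^r .
\]
By ({\bf R}) and Kronecker's theorem, every point of $\mathcal O$ is a limit of vectors $\nv-q\lambda\in\V$, with $\nv$ in our residue class and $q\to\infty$. So~\eqref{eq:equal} and induction on $N$ show that each polynomial $R_N$ vanishes on $\V$. Hence all derivatives of $g_d$ at $\lambda$ along $\V$ vanish. By analyticity and homogeneity, $g_d=0$ for all $d$.

\emph{Step 4: the order of the arcs.} The identity $g_3=0$ says that $\cL_3(\nv)-\tilde\cL_3(M\nv)$ is separable. At the point $M\nv$, the variable $\tilde\epsilon_i$ in~\eqref{eq:L23} equals $\epsilon_{j(i)}$. By~\eqref{eq:S3}, a node with parameter $\nu$ has
\[
-\partial_\epsilon\partial_{\epsilon'}S_3=K_\nu(\epsilon,\epsilon'):=\tfrac14\nu\,|\nu^3-1|^{-1/2}\,|\nu\epsilon'-\epsilon|^{-1/2}.
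\]
We have $K_\nu(\epsilon',\epsilon)=K_{1/\nu}(\epsilon,\epsilon')$. The functions $K_\nu$ are linearly independent near the diagonal, because their analytic continuations have different singularities.

Take the mixed derivative in $\epsilon_j$ and $\epsilon_{j'}$, for $j\ne j'$. We find that $\tilde\Gamma$ has exactly one node between arcs of classes $j$ and $j'$ if $j'=j\pm1$, and none otherwise. So the classes, read around $\tilde\Gamma$, traverse each edge of the cycle $\Z/k\Z$ exactly once. After a reflection, if needed, they appear in the order $1,\dots,k$, each as one block of consecutive arcs.

Suppose that the $j$-th block has more than one arc, and let $i$ be its last arc. Then $m_i\ge2$. So there are two residue classes, differing only in $n_j$, whose vectors $\cv$ and $\cv'$ satisfy $c_i\ne c_i'$. The difference $\cv-\cv'$ is supported on the $j$-th block. Subtracting the two identities $g_4=0$, we see that
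\[
\nabla\tilde\cL_3(M\nv)\cdot(\cv-\cv')
\]
is separable, since $\tilde\cL_2$ is. As $k\ge3$, only the node at the end of the $i$-th arc contributes to its mixed derivative in $n_j$ and $n_{j+1}$. That contribution is $(c_i-c_i')\,m_i\,\partial_{n_j}^2\partial_{n_{j+1}}\tilde S_{i,3}(\epsilon_j,\epsilon_{j+1})$, which does not vanish identically by~\eqref{eq:S3}. This is a contradiction. So each block is a single arc, $M$ is the identity, and $\tilde\Lambda_j=\Lambda_j$.

\emph{Step 5: the nodes.} The function $\tilde\cL(\nv+\cv)$ is a critical value of $\frac23\sum_jn_jy_j^3+\cW'(\yv)$, where $\cW'=\tilde\cW+\frac23\sum_jc_jy_j^3$. The expansions of $\cW$ and $\cW'$ agree up to degree $2$. Suppose they first differ in degree $d$, by a term $w(\yv)$. The critical point is nondegenerate after scaling, so the critical values differ by
\[
w\big(\Lambda_1/2n_1,\dots,\Lambda_k/2n_k\big)+O(q^{-d-1}).
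\]
This contradicts $g_d=0$. Hence $\cW$ and $\cW'$ have the same expansion. Since $k\ge3$, only $S_j$ contributes to the mixed derivative of~\eqref{eq:W} in $y_j$ and $y_{j+1}$. So the $j$-th nodes are equivalent.
\end{proof}

\section{Recovering a node}\label{sec:node}

This section is local. We move the node to the origin and rotate it to $\psi=0$, which does not change the expansion of $S$. The arcs before and after the node then have support functions
\[
h_\pm(\psi)=\tfrac12r_\pm\psi^2+O(\psi^3),\qquad r_-\ne r_+ .
\]
We write $\ell_\pm$, $[\,\cdot\,]_\pm$, $\tau_\pm$ and $\epsilon_\pm$ for the associated objects, with base point $a=0$. A second node is normalised in the same way.

\begin{proposition}\label{prop:node}
Equivalent nodes have $\tilde\nu=\nu$. Moreover, $\tilde h_-=h_-$ and $\tilde h_+=h_+$ in each of the following cases:
\begin{enumerate}[(a)]
\item $\tilde h_\pm-h_\pm=O(\psi^4)$ for at least one sign;
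\item the Taylor coefficients of $h_-$ and $h_+$ generate a field of infinite transcendence degree over $\Q$.
\end{enumerate}
\end{proposition}

We work with formal power series, for which the identities of Lemma~\ref{lem:normal} are exact. In $\R[[\varphi,p]]$ we give \emph{weight} $1$ to $\varphi$ and weight $2$ to $p$. The weight of a series is the lowest weight of its terms, and $G_w$ is the part of $G$ of weight $w$. In $\R[[\psi,\theta]]$ we use the ordinary degree and order. Up to terms of higher weight,
\begin{equation}\label{eq:leading}
\tau_\pm=\tfrac12r_\pm^{1/3}\varphi,\qquad\epsilon_\pm=r_\pm^{-1/3}(r_\pm\varphi^2-2p).
\end{equation}

\subsection{A simultaneous conjugacy}

Equivalence of nodes gives one change of variables that works for both arcs.

\begin{lemma}\label{lem:conjugacy}
Let two nodes be equivalent. Then $\tilde\nu=\nu$. Set $s=(r_\pm/\tilde r_\pm)^{1/3}$. There is a formal symplectic map $\chi=(\tilde\varphi,\tilde p)$, equal to $(s\varphi,p/s)$ up to terms of higher weight, with the following properties for both signs.
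\begin{enumerate}[(a)]
\item We have $\chi\circ\ell_\pm=\tilde\ell_\pm(\tilde\psi_\pm,\tilde\theta_\pm)$, where $\tilde\psi_\pm=s\psi+\cdots$ is even in $\theta$ and $\tilde\theta_\pm=s\theta+\cdots$ is odd in $\theta$. Also $\tilde y_\pm(\tilde\psi_\pm,\tilde\theta_\pm)=y_\pm(\psi,\theta)$.
\item Let $W(\varphi,p)$ satisfy $\mathrm dW=\tilde p\rmd\tilde\varphi-p\rmd\varphi$ and $W(0)=0$. Then
\begin{equation}\label{eq:action}
[W]_\pm=2\tilde h_\pm(\tilde\psi_\pm)\sin\tilde\theta_\pm-2h_\pm(\psi)\sin\theta .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\epsilon_+=E(\tau_-,\epsilon_-)$. By~\eqref{eq:leading},
\[
E(\tau,y^2)=\nu^{-1}\big(4(\nu^3-1)\tau^2+y^2\big)+\text{terms of degree at least }3 .
\]
The common tangent that defines $S(\epsilon,\epsilon')$ has $\epsilon_-=\epsilon$, $\epsilon_+=\epsilon'$ and $\tau_-=-\partial_\epsilon S$. Hence $E(-\partial_\epsilon S,\epsilon)=\epsilon'$, and likewise for the second node.

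Put $y=\sqrt\epsilon$. By equivalence and homogeneity, $\partial_\epsilon(S-\tilde S)\sim\alpha(y)$ for a power series $\alpha$ without constant term. So the series
\[
\tilde E(\tau+\alpha(y),y^2)-E(\tau,y^2)
\]
vanishes to all orders after the substitution $\tau=-\partial_\epsilon S$. The pairs $(-\partial_\epsilon S_3,y)$ fill an open set, since $\partial_\epsilon\partial_{\epsilon'}S_3\ne0$. The series therefore has no lowest homogeneous part, and it is zero.

As $\nu\ne1$, the equation $\partial_\tau E(\tau,y^2)=0$ has a unique formal solution $\tau(y)$ vanishing at $0$, and this solution is even in $y$. The same holds for $\tilde E$. The two solutions differ by $\alpha(y)$, so $\alpha(y)=\alpha_-(y^2)$ for a power series $\alpha_-$. Comparing the coefficients of $y^2$ now gives $\tilde\nu=\nu$.

Define $\chi$ by
\[
(\tilde\tau_-,\tilde\epsilon_-)\circ\chi=(\tau_-+\alpha_-(\epsilon_-),\epsilon_-).
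\]
It is symplectic, and~\eqref{eq:leading} gives its leading part. We have just shown that $\tilde\epsilon_+\circ\chi=\epsilon_+$. Since $\chi$ is symplectic, it follows that $\tilde\tau_+\circ\chi=\tau_++\alpha_+(\epsilon_+)$ for a series $\alpha_+$ without constant term.

Fix a sign and drop it from the notation. By Lemma~\ref{lem:normal}, $(\tau,\epsilon)\circ\ell=(t+y/2,\,y^2)$, where $t=\frac12r^{1/3}\psi+\cdots$ is even in $\theta$ and $y=r^{1/3}\theta+\cdots$ is odd in $\theta$. The map $(\psi,\theta)\mapsto(t,y)$ is formally invertible. So the equations $\tilde t=t+\alpha_\pm(y^2)$ and $\tilde y=y$ define $\tilde\psi$ and $\tilde\theta$ as in (a). By~\eqref{eq:generating}, the two sides of~\eqref{eq:action} have the same differential. Both vanish at the origin, which proves (b).
\end{proof}

\subsection{Two parabolas}

The curvature jump enters through the next lemma. For a polynomial $G(\varphi,p)$ and $r>0$, set
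\[
G^r(\psi,\theta)=G\big(\psi+\theta,\ r\psi(\theta+\psi/2)\big),\qquad[G]^r=G^r(\psi,\theta)-G^r(\psi,-\theta).
\]
If a series $G$ has no terms of weight less than $w$, then $[G]_\pm$ has order at least $w$, and its part of degree $w$ is $[G_w]^{r_\pm}$.

\begin{lemma}\label{lem:parabolas}
Let $G\ne0$ be a polynomial all of whose terms have weight $w\ge1$.
\begin{enumerate}[(a)]
\item One of $[G]^{r_-}$ and $[G]^{r_+}$ is nonzero and has degree at least $w/2-1$ in $\theta$.
\item If $w\ge4$ and $[G]^{r_\pm}=c_\pm\psi^{w-1}\theta$, then $w=4$ and $c_-c_+\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G=\sum_{l\le w/2}g_l\varphi^{w-2l}p^l$, so that
\[
G^r=\sum_lg_l\,r^l\psi^l(\theta+\psi)^{w-2l}(\theta+\psi/2)^l .
\]
Let $l$ be the least index with $g_l\ne0$. If $w-l$ is odd, the coefficient of $\psi^l\theta^{w-l}$ is $g_lr^l\ne0$. If $w-l$ is even, the coefficient of $\psi^{l+1}\theta^{w-l-1}$ is
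\[
r^l\big((w-3l/2)\,g_l+r\,g_{l+1}\big).
\]
It cannot vanish at both $r_-$ and $r_+$, since $w-3l/2>0$. In either case we have found an odd power of $\theta$ with exponent at least $w-l-1\ge w/2-1$. This proves (a).

In (b) this exponent is $1$. So $w=4$ and $l=2$, that is, $G=g_2p^2$. Then $c_\pm=2g_2r_\pm^2\ne0$.
\end{proof}

\begin{remark}
The quadratic Hamiltonians $\varphi p$ and $p^2$ both have odd parts $[G]^r$ that are linear in $\theta$. They account for the two free parameters in Proposition~\ref{prop:node}(a).
\end{remark}

\subsection{Proof of Proposition~\ref{prop:node}}

We use the objects of Lemma~\ref{lem:conjugacy}, which already gives $\tilde\nu=\nu$.

\emph{Part (a).} Here $s=1$ and $\tilde r_\pm=r_\pm$. Suppose that
\[
\tilde h_\pm-h_\pm=c_\pm\psi^{w-1}+O(\psi^w),\qquad(c_-,c_+)\ne(0,0),\quad w\ge4 .
\]
Let $e\in\{1,2,\dots,\infty\}$ be maximal such that $\tilde\varphi-\varphi$ has weight at least $1+e$ and $\tilde p-p$ has weight at least $2+e$. The series $G=W-p(\tilde\varphi-\varphi)$ satisfies
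\[
\mathrm dG=(\tilde p-p)\rmd\tilde\varphi-(\tilde\varphi-\varphi)\rmd p,
\]
so it has weight exactly $3+e$.

For either sign, the series $\tilde\psi-\psi$ and $\tilde\theta-\theta$ have order at least $1+e$. By~\eqref{eq:generating} and Taylor's formula, $2h(\tilde\psi)\sin\tilde\theta-2h(\psi)\sin\theta$ equals $[p(\tilde\varphi-\varphi)]$ up to terms of order at least $3+2e$. Subtracting this from~\eqref{eq:action}, we obtain
\[
[G]_\pm=2(\tilde h_\pm-h_\pm)(\tilde\psi_\pm)\sin\tilde\theta_\pm+\text{terms of order at least }3+2e .
\]
If $3+e<w$, then $[G_{3+e}]^{r_\pm}=0$ for both signs, contradicting Lemma~\ref{lem:parabolas}(a). So $3+e\ge w$ and $[G_w]^{r_\pm}=2c_\pm\psi^{w-1}\theta$. Lemma~\ref{lem:parabolas}(b) gives $w=4$ and $c_-c_+\ne0$, contrary to the hypothesis.

\medskip
\emph{Part (b).} For each sign, write
\[
\tilde\psi=A(\psi)+X(\psi,\theta),\qquad\frac{\sin\tilde\theta}{\sin\theta}=B(\psi)+Y(\psi,\theta),
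\]
where $X$ and $Y$ are divisible by $\theta^2$, $A=s\psi+\cdots$ and $B=s+\cdots$.

Suppose first that $X=Y=0$ for one sign. Since $\chi$ is symplectic,~\eqref{eq:generating} gives
\[
\tilde\rho(A)\,A'B\,\partial_\theta\tilde\theta=\rho .
\]
So $\partial_\theta\tilde\theta$ does not depend on $\theta$, and $\tilde\theta=B\theta$. The cubic terms of $\sin(B\theta)=B\sin\theta$ then give $B=1$. The identity $\tilde y=y$, at first order in $\theta$, gives $\tilde\rho(A)=\rho$. Hence $A'=1$ and $\tilde\rho=\rho$ on this side, and part (a) finishes the proof.

Suppose now that $(X,Y)\ne(0,0)$ for both signs. We derive a contradiction. Let $e_\pm\ge2$ be the lowest degree that occurs in $X$ or $\psi Y$. Let $X_*$ and $Y_*$ be the parts of degree $e_\pm$ of $X$ and $\psi Y$, respectively. Set $e=\max\{e_-,e_+\}$. Choose $N\ge4e$ so large that, for both signs,
\begin{equation}\label{eq:nonzero}
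nX_*+Y_*\ne0\qquad\text{for all }n\ge N .
\end{equation}

We use ({\bf T}) to differentiate~\eqref{eq:action} with respect to the table. This device is the algebraic form of Sard's theorem. Let $\mathbb K$ be the field generated by the coefficients of degree less than $N$ of $h_\pm$ and $\tilde h_\pm$. By hypothesis, some coefficient of $h_-$ or $h_+$ is transcendental over $\mathbb K$. So there is a derivation $\der$ of the field $\R$ that vanishes on $\mathbb K$ but not on that coefficient~\cite[Ch.~VIII, \S5]{Lang}. We let $\der$ act on power series coefficient by coefficient. It obeys the chain rule
\[
\der(f\circ g)=(\der f)\circ g+(Df\circ g)\,\der g,
\]
and it annihilates the series $\sin$ and $\cos$.

Apply $\der$ to~\eqref{eq:action}. By~\eqref{eq:generating}, the terms on the right containing $\der\tilde\psi$ and $\der\tilde\theta$ add up to
\[
(\tilde p\circ\ell)\,\der(\tilde\varphi\circ\ell)-(\text{the same with }\theta\text{ replaced by }-\theta).
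\]
Moreover,
\begin{align*}
\der(\tilde\varphi\circ\ell)&=(\der\tilde\varphi)\circ\ell+(\partial_p\tilde\varphi\circ\ell)\,\der(p\circ\ell),\\
\der(W\circ\ell)&=(\der W)\circ\ell+(\partial_pW\circ\ell)\,\der(p\circ\ell).
\end{align*}
The terms in $\der(p\circ\ell)$ cancel, because $\partial_pW=\tilde p\,\partial_p\tilde\varphi$. We are left with
\begin{equation}\label{eq:linear}
[G]_\pm=2(\der\tilde h_\pm)(\tilde\psi_\pm)\sin\tilde\theta_\pm-2(\der h_\pm)(\psi)\sin\theta,\qquad
G=\der W-\tilde p\,\der\tilde\varphi .
\end{equation}
The series $G$ is the same for both signs and has no constant term.

Let $n\ge N$ be the least of the orders of the four series $\der h_\pm$ and $\der\tilde h_\pm$. It is finite by the choice of $\der$. The right side of~\eqref{eq:linear} has order at least $n+1$. For $0\le i<e$, its part of degree $n+1+i$ is divisible by $\psi^{n-i}$. Indeed, in any product that contributes to this degree, at most $i$ of the factors $\tilde\psi$ supply a term other than $s\psi$. So this part has degree at most $2i+1\le2e-1$ in $\theta$.

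Let $w$ be the weight of $G$. The case $w\le n$ is impossible by Lemma~\ref{lem:parabolas}(a). So is the case $n<w\le n+e$, because then $w/2-1>2e-1$. Hence $w>n+e$. Dividing~\eqref{eq:linear} by $2\sin\theta$, we conclude that, for both signs,
\begin{equation}\label{eq:high}
(\der\tilde h)(A+X)\cdot(B+Y)-(\der h)(\psi)\quad\text{has order at least }n+e .
\end{equation}
The terms of degree $n$ show that $\der\tilde h=c\psi^n+\cdots$ with $c\ne0$ for at least one sign. For that sign, subtract from~\eqref{eq:high} its value at $\theta=0$. The result still has order at least $n+e$. But its part of degree $n-1+e_\pm$ is
\[
c\,s^n\psi^{n-1}(nX_*+Y_*),
\]
which is nonzero by~\eqref{eq:nonzero}. This is the desired contradiction. \qed

\section{Spectral determination}\label{sec:determination}

It remains to pass from one node to the whole curve.

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
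Reflect and relabel $\tilde\Gamma$ as in Proposition~\ref{prop:decode}. Then $\tilde\Lambda_j=\Lambda_j$, corresponding nodes are equivalent, and $\tilde\nu_j=\nu_j$ by Proposition~\ref{prop:node}. This is the first assertion of Theorem~\ref{thm:C}.

The Taylor coefficients of $h_\pm$ at a node generate the same field as the one-sided derivatives of the curvature. So, under the hypotheses of Theorem~\ref{thm:A} or of Theorem~\ref{thm:C}(a), Proposition~\ref{prop:node} shows that the two curves have the same germ at one node, say the $j$-th. Rotate $\tilde\Gamma$ so that $\tilde a_j=a_j$.

By analyticity, $\tilde\rho_{j+1}=\rho_{j+1}$ on the shorter of the intervals $[a_j,a_{j+1}]$ and $[a_j,\tilde a_{j+1}]$. These functions are positive and $\tilde\Lambda_{j+1}=\Lambda_{j+1}$, so $\tilde a_{j+1}=a_{j+1}$. The curves thus agree on one side of the next node. By Proposition~\ref{prop:node}(a) they agree on the other side too. After $k$ steps we obtain $\tilde\rho=\rho$, so the curves differ by a translation.

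Finally, let both curves be circular polygons. The equalities $\tilde\nu_j=\nu_j$ give $\tilde\rho_j=c\rho_j$ for a single constant $c$. Then $\tilde\Lambda_j=\Lambda_j$ gives $c^{1/3}(\tilde a_j-\tilde a_{j-1})=a_j-a_{j-1}$. Summing over $j$ yields $c=1$, which proves Theorem~\ref{thm:C}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
For each finite sequence of arcs of $\Gamma^0$, consider the perimeter of the closed polygons with successive vertices on the analytic extensions of those arcs. It is smooth where consecutive vertices are distinct. Every periodic trajectory is a critical point of one of these countably many functions. This includes trajectories that hit a node, because $\Gamma^0$ is $C^1$. By Sard's theorem the length spectrum has measure zero.

By Lemma~\ref{lem:perimeter}, $L_q(\Gamma^t)$ is continuous in $t$. It takes values in this null set, so it is constant. Theorem~\ref{thm:A} now applies to every $\Gamma^t$.
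\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:generic}}\label{app:generic}

Take a nonzero integer vector $(m_1,\dots,m_k)$, with $m_i\ne0$. Choose a polynomial $f\ne0$ with $\int_{a_{i-1}}^{a_i}f\,\rme^{\rmi\psi}\rmd\psi=0$, and replace $\rho_i$ by $\rho_i+tf$. Then $\Lambda_i$ is strictly concave in $t$, while the other $\Lambda_j$ are constant. So the closed set $\{\sum_jm_j\Lambda_j=0\}$ has empty interior.

The continuous linear map $\mathcal B\to\R^{N+1}$ that gives the $N$-jet of $\rho_1$ at $a_1$ is onto. Indeed, we can take any polynomial as $\rho_1$ and restore the closing condition with a combination of $\cos$ and $\sin$ on the second arc. This map is therefore open. So each nonzero polynomial with integer coefficients in the entries of the jet vanishes on a closed set with empty interior.

Hypotheses ({\bf R}) and ({\bf T}) hold outside these countably many sets, and Baire's theorem applies. \qed

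\section{Proof of Lemma~\ref{lem:normal}}\label{app:normal}

For $H=h-\frac12\rho^{1/3}\epsilon+O(\epsilon^2)$, set
\[
\mathcal D(\psi,\theta,y)=\tfrac23y^3+\int_{\psi-\theta}^{\psi+\theta}H(\varphi,y^2)\rmd\varphi-2h(\psi)\sin\theta .
\]
The function $y^{-3}\mathcal D(\psi,yt,y)$ is smooth and even in $y$. At $y=0$ it equals $\frac13\rho t^3-\rho^{1/3}t+\frac23$. This cubic has a nondegenerate critical point at $t=\rho^{-1/3}$, with critical value $0$. The critical point continues to a smooth function $t(\psi,y)$ that is even in $y$.

Adding $g(\varphi)\epsilon^l$ to $H$, with $l\ge2$, changes the critical value by
\[
2\rho(\psi)^{-1/3}g(\psi)\,y^{2l-2}+O(y^{2l}).
\]
So there is a unique Taylor series of $H$ in $\epsilon$ for which the critical value is $O(y^\infty)$. Borel's lemma realises it by a smooth function. Adding a solution of $h_0''+h_0=0$ to both $h$ and $H$ leaves $\mathcal D$ unchanged. Hence the series of $H-h$ depends only on $\rho$.

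Let $y(\psi,\theta)$ be the inverse of $y\mapsto\theta=y\,t(\psi,y)$. On its graph, $\partial_\theta\mathcal D=0$ and $\mathcal D$ vanishes to infinite order at $\theta=0$. This gives (c), and shows that $\partial_\psi\mathcal D$ and $\partial_y\mathcal D$ are $O(\theta^\infty)$ there. The identities for $\partial_\theta\mathcal D$ and $\partial_\psi\mathcal D$ say that
\[
H(\psi\pm\theta,y^2)=h(\psi)\cos\theta\pm h'(\psi)\sin\theta+O(\theta^\infty),
\]
which is (a). Since
\[
\partial_y\mathcal D=2y\big(y-\tau(\psi+\theta,y^2)+\tau(\psi-\theta,y^2)\big),
\]
we obtain (b). Finally, $\mathrm dp\wedge\mathrm d\varphi=\partial_\epsilon H\rmd\epsilon\wedge\mathrm d\varphi=\mathrm d\tau\wedge\mathrm d\epsilon$. \qed

\end{document}
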